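\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\les}{\lesssim}
\newcommand{\nn}{\mathsf n}
\newcommand{\ee}{\mathsf e}
\newcommand{\kk}{\mathsf k}
\newcommand{\gf}{\mathsf g}
\newcommand{\mm}{\mathfrak m}
\newcommand{\En}{\mathfrak E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\jt}{\langle t\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
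\DeclareMathOperator{\tr}{tr}

\title[Wave equations in variable negative curvature]{Global existence for quasilinear wave equations in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be the universal cover of an arbitrary closed manifold of negative sectional curvature and dimension $n\ge2$. We prove that scalar quasilinear wave equations on $M$ which come from a Lagrangian have global solutions for data that are small in an unweighted Sobolev space. Quadratic terms are allowed, no null condition is imposed, and the linear part may be shifted to the bottom of the spectrum. In particular, small irrotational perturbations of a compressible fluid at rest never form shocks. On a general Cartan--Hadamard manifold of bounded geometry with curvature at most $-1$, the lifespan exceeds every power of the inverse size of the data. The proof uses no decay of the solution. Instead, two high-frequency dispersive estimates are used to show that small energy forces regularity.
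\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that negative curvature can take the place of the null condition in the small-data theory of quasilinear wave equations
\[
\pa_t^2\phi-\Delta\phi+m\phi=F(x,\phi,\pa\phi,\pa^2\phi),
\]
even when the curvature is far from constant and has no limit at infinity. Such manifolds generally have no Killing fields, and little is known about the decay of their low-frequency waves. We therefore do without decay of the solution. We prove two dispersive estimates at high frequency, and deduce that a solution with small data stays smooth as long as its energy stays small. This gives global existence for equations with a conserved energy, including the equations of irrotational compressible flow.

\subsection{Negatively curved manifolds}
The following assumption is in force throughout.

\begin{hypothesis}\label{H}
$(M,g)$ is a complete simply connected Riemannian manifold of dimension $n\ge2$ with sectional curvatures at most $-1$. The curvature tensor and each of its covariant derivatives are bounded.
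\end{hypothesis}

We call $M$ \emph{cocompact} if it is the universal cover of a closed manifold $M_0=\Gamma\backslash M$. After rescaling, the universal cover of any closed negatively curved manifold satisfies Hypothesis \ref{H}.

Let $\rho=(n-1)/2$, and let $\la_0$ be the bottom of the spectrum of $-\Delta$. McKean's inequality states that $\la_0\ge\rho^2$. We fix a constant $m\ge-\la_0$ and put
\[
L=-\Delta+m\ge0 .
\]
The choice $m=0$ gives the wave equation and $m=-\la_0$ gives the shifted wave equation. On hyperbolic space $\mathbb H^n$ one has $\la_0=\rho^2$.

\subsection{Quasilinear wave equations}
With $\pa=(\pa_t,\na)$, we study the real scalar problem
\begin{equation}\label{eq}
\begin{cases}
\pa_t^2\phi+L\phi=F:=h^{ij}(x,\phi,\pa\phi)\na_i\na_j\phi+h^i(x,\phi,\pa\phi)\na_i\pa_t\phi+h(x,\phi,\pa\phi),\\
(\phi,\pa_t\phi)|_{t=0}=(\phi_0,\phi_1).
\end{cases}
\end{equation}
The coefficients are smooth for small $(\phi,\pa\phi)$, and each of their covariant derivatives is bounded uniformly in $x$. At $(\phi,\pa\phi)=0$, the coefficients $h^{ij},h^i$ vanish and $h$ vanishes to second order. We call \eqref{eq} \emph{variational} if it is the Euler--Lagrange equation, solved for $\pa_t^2\phi$, of a Lagrangian
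\begin{equation}\label{lag}
\tfrac12\big(|\pa_t\phi|^2-|\na\phi|^2-m\phi^2\big)+\mathcal N(x,\phi,\pa\phi),
\end{equation}
where $\mathcal N$ is uniformly smooth in the same sense and vanishes to third order. Examples are the equations with right-hand sides $\phi^2$ and $\pa_t\phi\,\pa_t^2\phi$.

On $\R^3$, both examples have arbitrarily small solutions that blow up, by the work of John \cite{J1,J2}. Global existence holds there under the null condition of Klainerman \cite{K} and Christodoulou \cite{C}.

Waves disperse faster in negative curvature. Dispersive and Strichartz estimates, with applications to semilinear equations, were obtained on $\mathbb H^n$ by Tataru \cite{T} and Anker--Pierfelice--Vallarino \cite{APV}, on symmetric spaces by Anker--Zhang \cite{AZ}, and on nontrapping asymptotically hyperbolic manifolds by Sire--Sogge--Wang--Zhang \cite{SSWZ}. For general variable curvature, Sire--Sogge--Wang \cite{SSW} used energy identities to treat energy-subcritical power nonlinearities when $L$ is strictly positive. That argument alone does not reach \eqref{eq}, because the energy is far too weak to control the quantities in the continuation criterion.

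The closest earlier work is that of Dai and Wang \cite{DW1}. They proved small-data global existence for the shifted equation on $\mathbb H^n$, $n\ge3$, with compactly supported data and a quasilinear nonlinearity $F(\phi,\pa_t\phi,\pa_t^2\phi)$ subject to no null condition. Their proof commutes the equation with the Killing fields of $\mathbb H^n$, and their local energy estimate permits small perturbations of the hyperbolic metric that decay at infinity. In \cite{DW2} they treated semilinear Klein--Gordon equations on asymptotically hyperbolic manifolds. These results lead one to ask whether the null condition remains unnecessary when the symmetries and the model at infinity are removed. Our main theorem answers this for variational equations on all cocompact manifolds.

\begin{theorem}\label{main}
Let $M$ be cocompact, let $m\ge-\la_0$, and let \eqref{eq} be variational. There are an integer $s$ and $\ep_0>0$ such that, if
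\begin{equation}\label{data}
\|\phi_0\|_{H^{s+1}(M)}+\|\phi_1\|_{H^s(M)}\le\ep
\end{equation}
with $\ep\le\ep_0$, then \eqref{eq} has a unique global solution $(\phi,\pa_t\phi)\in C(\R;H^{s+1}\times H^s)$. It satisfies $|\pa^{\le2}\phi|\le C\ep$ on $\R\times M$, and it is smooth if the data are smooth.
\end{theorem}

Without a compact quotient, the curvature bound still rules out breakdown on every polynomial time scale.

\begin{theorem}\label{long}
Let $M$ satisfy Hypothesis \ref{H}, let $m>-\la_0$ or $m=-\rho^2$, and let \eqref{eq} be variational. There is an integer $s$ with the following property. For every $N$ there is $\ep_N>0$ such that, under \eqref{data} with $\ep\le\ep_N$, the solution exists for $|t|\le\ep^{-N}$.
\end{theorem}

\begin{remark}
Unlike \cite{DW1}, we assume a variational structure. It is used only to keep the energy small: the a priori estimate behind both theorems, Proposition \ref{apriori}, holds for every equation \eqref{eq}. We make no assumption on eigenvalues or resonances, and we do not claim decay or scattering. Negative curvature does not exclude eigenvalues, even embedded ones \cite{Don}. We do not know whether the solutions in Theorem \ref{long} are always global.
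\end{remark}

\subsection{Dispersive estimates for unperturbed and perturbed wave operators}
Fix a maximal $1$-separated set $\{x_a\}\subset M$. For integers $j\ge0$ and $1\le p\le\infty$, define norms of functions and of pairs by
\[
\|f\|_{X^{j,p}}=\big\|\big(\|f\|_{H^j(B(x_a,2))}\big)_a\big\|_{\ell^p},\qquad
\|(f_0,f_1)\|_{j,p}=\|f_0\|_{X^{j+1,p}}+\|f_1\|_{X^{j,p}} .
\]
Then $X^{j,2}=H^j$, and the spaces increase with $p$. We write $a\les b$ for $a\le Cb$.

\begin{theorem}[Unperturbed operator]\label{free}
There is $c>0$, depending only on $M$, such that for every $\beta\in C_c^\infty((0,\infty))$, every $N$, all sufficiently large $\mu$ and all $t\in\R$,
\[
\big\|\beta(\sqrt L/\mu)e^{it\sqrt L}\big\|_{X^{0,1}\to X^{0,\infty}}\les \mu^{n+2}e^{-c|t|}+\mu^{-N}\jt^{1/2}.
\]
If $M$ is cocompact, $\jt^{1/2}$ may be replaced by $\jt^{-N}$.
\end{theorem}

For a compact interval $I$, consider on $I\times M$ the operator
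\begin{equation}\label{P}
P=\pa_t^2+L-a^{ij}\na_i\na_j-a^i\na_i\pa_t-b^\alpha\pa_\alpha-b .
\end{equation}
We denote its real coefficients collectively by $\mathbf a=(a^{ij},a^i,b^\alpha,b)$, and its propagator on Cauchy data by $U(t,\tau)$. No decay of $\mathbf a$ in space or time is assumed.

\begin{theorem}[Perturbed operator]\label{pert}
There is $C_0\ge1$, depending only on $M$, with the following property. For every $N$ there are $k_0$ and $\ep'>0$ such that, if $\|\mathbf a\|_{C^{k_0}(I\times M)}\le\ep'$ and $\tau\le t$, then $U(t,\tau)f=w_1+w_2$ with
\[
\|w_1\|_{0,\infty}\les e^{-(t-\tau)/6}\|f\|_{n,1},\qquad \|w_2\|_{N,\infty}\les e^{C_0(t-\tau)}\|f\|_{n,1}.
\]
The constants do not depend on $I$.
\end{theorem}

To estimate a solution of \eqref{eq} at frequency $\la$ and time $t_0$, we linearize, in the spirit of Bony \cite{Bo}, only during the last $K\log\la$ units of time. The errors made in this period are either very small or very smooth. Waves produced somewhat earlier have already dispersed, by Theorem \ref{pert}. Waves from the remote past are controlled by Theorem \ref{free}, except for their low-frequency part, which is controlled by the energy.

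Theorem \ref{pert} rests on WKB estimates for expanding wave fronts, of the kind developed for fixed hyperbolic flows by Anantharaman--Nonnenmacher \cite{AN} and Nonnenmacher--Zworski \cite{NZ}. The difficulty in Theorem \ref{free} is the length of the time interval. The Hadamard parametrix, as used by B\'erard \cite{Be} and in bounded geometry by Huang--Sogge--Tao--Zhang \cite{HSTZ}, covers times of order $\log\mu$. Exponentiating it gives polynomial times. For all times one must sum the waves reflected back by the variations of the metric, and this sum is not absolutely convergent. We solve a Riccati equation for the logarithm of the Green function, and obtain the required cancellation from the exponential mixing of the geodesic flow, due to Dolgopyat \cite{Dol} and Liverani \cite{Li}. Mixing was applied to Green functions at and below $\la_0$ by Ledrappier--Lim \cite{LL}. The Riccati equation is a continuous analogue of the recursion for Green functions on trees; see, e.g., \cite{KLW}.

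\subsection{Compressible fluids}
Consider the isentropic Euler equations on $M$,
\begin{equation}\label{euler}
\pa_t\varrho+\operatorname{div}(\varrho\mathbf v)=0,\qquad \pa_t\mathbf v+\na_{\mathbf v}\mathbf v+\varrho^{-1}\na\mathsf p(\varrho)=0,
\end{equation}
with a smooth pressure law normalized by $\mathsf p'(1)=1$. On $\R^2$ and $\R^3$, arbitrarily small compactly supported perturbations of the state of rest can develop singularities; see Alinhac \cite{Al} and Sideris \cite{Si}.

\begin{theorem}\label{fluid}
Let $M$ be cocompact. There are $s$ and $\ep_0>0$ such that \eqref{euler} has a global smooth solution whenever $\varrho_0-1$ and $\mathbf v_0$ are smooth and compactly supported, $\mathbf v_0$ is curl free, and $\|(\varrho_0-1,\mathbf v_0)\|_{H^s}\le\ep_0$.
\end{theorem}

Section \ref{S2} contains geometric preliminaries and energy estimates. In Section \ref{S3} we deduce Theorems \ref{main} and \ref{long} from the linear estimates, which are then proved in Sections \ref{S4} and \ref{S5}. Section \ref{S6} treats fluids. The appendix proves the Sobolev inequality needed for the shifted equations.

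\section{Preliminaries}\label{S2}

\subsection{Functions of two points}
On $M\times M$ we write $r=d(x,y)$ and $\nn=\na_xr$, and $\pa_r$ is the derivative in $x$ along $\nn$. Let $B=\na_x\nn$. Then $B\nn=0$, and by Hessian comparison $B$ is bounded for $r\ge1$ and $\hat B:=B+\nn\otimes\nn\ge1$. Let $J(x,y)$ be the volume density in polar coordinates about $y$, so that $dx=J\,dr\,d\omega$. It is symmetric, $J\ge\sinh^{n-1}r$, and $\pa_r\log J=\Delta_xr$.

A function of $(x,y)$, possibly with values in the tensors at $x$, is \emph{regular} if its covariant derivatives of every order are bounded on each set $\{1\le r\le R\}$. Let $\mathcal P$ be the class of regular $a$ such that, for $r\ge1$,
\[
|\na_x^ia|\les1,\qquad |\na_x^i\na_y^ja|\les e^{-r/2}\qquad(i\ge0,\ j\ge1).
\]
It is closed under products and under $\na_x$. Let $\mathcal C$ be the class of regular scalar functions $\psi$ with $\na_x\psi\in\mathcal P$. Integration along geodesics gives $|\psi|\les r$ and $|\na_y^j\psi|\les1$ for $\psi\in\mathcal C$ and $j\ge1$. In particular $\mathcal C$ is preserved by exchanging $x$ and $y$.

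\begin{lemma}\label{class}
We have $r\in\mathcal C$. If $\psi$ is regular and $\pa_r\psi\in\mathcal P$, then $\psi\in\mathcal C$.
\end{lemma}

\begin{proof}
If a regular tensor satisfies $\na_\nn A+\mathcal MA=Z$ with $\mathcal M\ge1$, then $\pa_r|A|\le-|A|+|Z|$. Hence $A$ inherits from $Z$ either of the bounds $O(1)$ and $O(e^{-r/2})$.

We estimate $A=\na_x^i\na_y^j\nn$ by induction on $(j,i)$ in lexicographic order. The cases $j=0$, $i\le1$ are known. In the other cases, differentiating $\na_\nn\nn=0$ gives
\[
\na_\nn A+BA+\sum A(\dots,B\,\cdot,\dots)=Z,
\]
where the sum is over the $i$ slots created by $\na_x$. Here $Z$ is a sum of products of derivatives of the curvature and of derivatives of $\nn$ already estimated. If $j\ge1$, every product has a factor containing $\na_y$. Differentiating $|\nn|^2=1$ shows that $\langle A,\nn\rangle$ is a sum of the same kind, so we may replace $BA$ by $\hat BA$. As $B\ge0$, the first paragraph applies, and $\nn\in\mathcal P$.

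For the second assertion, apply the same induction to
$\na_\nn\na_x\psi+\hat B\na_x\psi=\na_x\pa_r\psi+(\pa_r\psi)\nn\in\mathcal P$.
\end{proof}

Fix a smooth $\vartheta:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $\psi\in\mathcal C$, the function $\vartheta(r)\psi$ satisfies the derivative bounds of $\mathcal C$ on all of $M\times M$.

Let $(x|y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$ be the Gromov product. If $|\na_ya(x,y)|\le e^{-\alpha d(x,y)}$ for all $y$, then
\begin{equation}\label{holder}
|a(x,y)-a(x,y')|\le2\alpha^{-1}e^{-\alpha(y|y')_x}.
\end{equation}
Indeed, by the triangle inequality, the point of $[y,y']$ at distance $t$ from $y$ is at distance at least $(y|y')_x+|t-(x|y')_y|$ from $x$. We also use the thinness of triangles:
\begin{equation}\label{thin}
d(z,p)\le(x|y)_z+C\qquad\text{if }p\in[x,y]\text{ and }d(x,p)=(y|z)_x .
\end{equation}

\begin{lemma}\label{defect}
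Let $\psi$ satisfy the bounds of $\mathcal C$ on $M\times M$ and be bounded on the diagonal. Put $[\psi](x,p,z)=\psi(x,z)-\psi(x,p)-\psi(p,z)$. On any set where $(x|z)_p$ is bounded, $u=[\psi]$ satisfies
\begin{equation}\label{tame}
|\na_x^i\na_p^l\na_z^ju|\les e^{-(i\,d(x,p)+j\,d(p,z))/2}\qquad(i+l\le1,\ j\le1).
\end{equation}
\end{lemma}

\begin{proof}
We have $d(x,z)=d(x,p)+d(p,z)+O(1)$, so the bounds for $\na_pu$ and for the mixed derivatives are immediate. Since $(x|p)_z=d(p,z)-(x|z)_p$, the bound for $\na_zu=\na_z\psi(x,z)-\na_z\psi(p,z)$ follows from \eqref{holder}. The bound for $\na_xu$ is symmetric. To bound $u$, integrate $\na_zu$ along $[p,z]$, on which $(x|\cdot)_p\le(x|z)_p$.
\end{proof}

\subsection{Smoothing operators and energy estimates}
A uniform partition of unity and normal coordinates exhibit $X^{j,p}$ as a retract of $\ell^p(H^j(\R^n))$. We may therefore interpolate in $p$, and apply Sobolev, Moser and elliptic estimates ball by ball. Fourier cutoffs in these charts give smoothing operators $S_\la$, $\la\ge1$. With $\dot S_\la=S_{2\la}-S_\la$, they satisfy
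\begin{equation}\label{smooth}
\begin{gathered}
\|S_\la f\|_{j',p}\les\la^{(j'-j)_+}\|f\|_{j,p},\qquad \|\dot S_\la f\|_{j',p}\les\la^{j'-j}\|f\|_{j,p},\\
\|(1-S_\la)f\|_{j',p}\les\la^{j'-j}\|f\|_{j,p}\quad(j'\le j).
\end{gathered}
\end{equation}

Call $m$ \emph{admissible} if it is allowed in Theorem \ref{main} or Theorem \ref{long}, and define the energy norm by $\|(f_0,f_1)\|_E^2=\|\sqrt Lf_0\|_{L^2}^2+\|f_1\|_{L^2}^2$. The next lemma is proved in the appendix.

\begin{lemma}\label{sob}
If $m$ is admissible, $\varphi\in C_c^\infty(\R)$ and $\nu\ge1$, then for $f\in H^1\times L^2$,
\[
\|f\|_{0,3}\les\|f\|_E,\qquad \|\varphi(\sqrt L/\nu)f\|_{j,3}\les\nu^j\|f\|_E\quad(j\ge0).
\]
\end{lemma}

We also need energy estimates whose growth rate does not depend on the number of derivatives.

\begin{lemma}\label{energy}
For each even $N\ge0$ there is $\ep'>0$ with the following property. Suppose that $\nu\ge1$, $|\mathbf a|+|\pa_t\mathbf a|\le\ep'$, and $|\na^j\mathbf a|\le\ep'\nu^{j-1}$ for $1\le j\le N+1$. Put $\|f\|_{N,p;\nu}=\sum_{j\le N}\nu^{-j}\|f\|_{j,p}$. Then for $\tau\le t$, uniformly in $\nu$,
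\[
\|U(t,\tau)f\|_{N,2;\nu}\les e^{(t-\tau)/100}\|f\|_{N,2;\nu},\qquad
\|U(t,\tau)f\|_{N,p;\nu}\les e^{C_0(t-\tau)}\|f\|_{N,p;\nu},
\]
where $C_0$ depends only on $M$.
\end{lemma}

\begin{proof}
Let $\eta=1/100$ and
\[
\mathsf E(w)=\|\pa_tw\|_{L^2}^2+\langle Lw,w\rangle+\eta^2\|w\|_{L^2}^2+\int a^{ij}\na_iw\na_jw\,dx .
\]
Since $L\ge0$, this is comparable to $\|(w,\pa_tw)\|_{0,2}^2$. Integration by parts gives
$\mathsf E'\le(\eta+C\ep')\mathsf E+C\|Pw\|_{L^2}\mathsf E^{1/2}$.
By elliptic regularity and interpolation, $\mathsf E_N=\sum_{l\le N/2}\nu^{-4l}\mathsf E(L^lw)$ is comparable to $\|(w,\pa_tw)\|_{N,2;\nu}^2$.

Only the terms containing $\mathbf a$ contribute to $[P,L^l]w$. A term with $j\ge1$ derivatives on $\mathbf a$ has $L^2$ norm at most $C\ep'\nu^{j-1}\|(w,\pa_tw)\|_{2l+1-j,2}$. A term with none has norm at most $C\ep'\|(w,\pa_tw)\|_{2l,2}$. Hence $Pw=0$ implies $\mathsf E_N'\le(\eta+C_N\ep')\mathsf E_N$, which gives the first bound.

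The propagation speed is at most $2$. Thus during $[\tau,t]$ each ball $B(x_a,2)$ influences, and is influenced by, $O(e^{C(t-\tau)})$ others, with $C$ depending only on $M$. Schur's test gives the second bound.
\end{proof}

We use the same constant $C_0$ here and in Theorem \ref{pert}.

\section{Global existence for quasilinear wave equations}\label{S3}

\subsection{Bootstrap quantities}
In this section we assume Theorems \ref{free} and \ref{pert}, and $m$ is admissible. Write $u=(\phi,\pa_t\phi)$ and $\cF(u)=(0,F)$, and let $U_0(t)$ be the propagator of $\pa_t^2+L$. For a solution $u\in C([0,t_*];H^{2k+1}\times H^{2k})$, define
\[
A=\sup_{0\le t\le t_*}\|u(t)\|_{k,3},\qquad \En=\sup_{0\le t\le t_*}\|u(t)\|_E .
\]
The exponent $3$ is chosen because the product of two $\ell^3$ sequences lies in the dual space $\ell^{3/2}$. For $k\ge n+2$ and small $A$, the local Moser estimates give
\begin{equation}\label{quad}
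\|\cF(u)\|_{k-1,3/2}\les A^2 .
\end{equation}

\begin{proposition}\label{apriori}
For any equation \eqref{eq} there are an integer $k$ and $\delta_0>0$ with the following property. Let $N_*\ge1$, and let $\Lambda$ be sufficiently large in terms of $N_*$. Suppose that \eqref{data} holds with $s=2k$, that $A\le\delta_0$, and that either $M$ is cocompact or $t_*\le\Lambda^{N_*}$. Then
\[
A\le C(\Lambda^k\En+\ep+A^2),
\]
where $C$ may depend on $N_*$, but not on $\Lambda$ or $t_*$.
\end{proposition}

By \eqref{smooth} and Lemma \ref{sob}, $\|S_\Lambda u\|_{k,3}\les\Lambda^k\En$. It therefore suffices to prove
\begin{equation}\label{goal}
\|\dot S_\la u(t_0)\|_{k,3}\les\la^{-1}(\En+\ep+A^2)\qquad(\la\ge\Lambda,\ 0\le t_0\le t_*),
\end{equation}
and to sum over $\la=2^j\Lambda$.

\subsection{Linearization on a logarithmic interval}
Put $\sigma=n+5$. For all $j$ and $N$ and large $\mu$, Theorem \ref{free} implies
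\begin{equation}\label{D0}
\|\beta(\sqrt L/\mu)U_0(t)f\|_{0,3}\les\mu^{\sigma-j}\big(e^{-ct/3}+\mu^{-N}\jt^{-2}\big)\|f\|_{j,3/2}.
\end{equation}
This holds for all $t\ge0$ in the cocompact case, and for $0\le t\le\mu^{2N_*}$ in general. To see it, interpolate with the $L^2$ bound, which takes the cube root of the constant. Then write $\beta(\sqrt L/\mu)=\mu^{-2l}\beta_l(\sqrt L/\mu)L^l$ with $l=\lfloor j/2\rfloor$, and use the elliptic estimate $\|w\|_{X^{2,3}}\les\|w\|_{X^{0,3}}+\|Lw\|_{X^{0,3}}$ for the first component.

We now choose the parameters. Set
\[
K=25(n+3),\qquad K'=K+3c^{-1}(C_0K+\sigma+3).
\]
Let $k_0$ be given by Theorem \ref{pert} for an integer $N_1\ge(C_0+1)K'$, and fix an integer
\[
k\ge\max(k_0+n+2,\ C_0K+n+7).
\]
None of these depends on $N_*$. Given $\la$ and $t_0$, put
\[
\nu=\la^{1-1/k},\quad T=K\log\la,\quad T'=K'\log\la,\quad t_1=(t_0-T-1)_+,\quad t_2=(t_0-T')_+ .
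\]
Note that $\nu^k=\la^{k-1}$ and $\nu\ge\la^{1/2}$.

Let $v=S_\nu u$ and $\chi(t)=\vartheta(t-t_0+T+2)$. Thus $\chi=0$ for $t\le t_0-T-1$, and $\chi=1$ for $t\ge t_0-T$. Let $P$ be $\pa_t^2+L$ minus $\chi$ times the linearization of $F$ at $v$. It has the form \eqref{P}. Duhamel's formula for $P$ gives
\begin{equation}\label{duh}
u(t_0)=U(t_0,t_2)u(t_2)+\int_{t_2}^{t_0}U(t_0,\tau)\big[(1-\chi)\cF(u)+\chi R_1+\chi R_2\big](\tau)\,d\tau,
\end{equation}
where
\[
R_1=\cF(v)-\cF'(v)v,\qquad R_2=\cF(u)-\cF(v)-\cF'(v)(u-v).
\]

The equation gives $\|\pa_t^ju\|_{k-j,3}\les A$ for $j\le k_0$. By \eqref{smooth}, Sobolev embedding and the chain rule,
\[
\|\mathbf a\|_{C^{k_0}}\les A,\qquad |\na^j\mathbf a|\le C_jA\nu^{j-1}\quad(j\ge1).
\]
Fix an even integer $N_2\ge k(k+C_0K'+2)$. We take $\delta_0$ so small that Theorem \ref{pert} applies with $N=N_1$, and Lemma \ref{energy} applies with $N=0$ and $N=N_2$.

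For $t_2\le\tau\le t_0$ we have $\la^{-N_1}e^{C_0(t_0-\tau)}\le e^{-(t_0-\tau)}$. Hence Theorem \ref{pert} and Lemma \ref{energy} give
\[
\|\dot S_\la U(t_0,\tau)f\|_{k,\infty}\les\la^ke^{-(t_0-\tau)/6}\|f\|_{n,1},\qquad
\|\dot S_\la U(t_0,\tau)f\|_{k,2}\les\la^ke^{(t_0-\tau)/100}\|f\|_{n,2}.
\]
Since $\frac1{18}-\frac1{150}>\frac1{25}$, interpolation yields
\begin{equation}\label{D1}
\|\dot S_\la U(t_0,\tau)f\|_{k,3}\les\la^ke^{-(t_0-\tau)/25}\|f\|_{n,3/2}.
\end{equation}

\subsection{Estimate of a dyadic piece}
Let $\Pi=\varphi(\sqrt L/\nu)$, where $\varphi\in C_c^\infty(\R)$ equals $1$ near $0$. In \eqref{duh} we split $u(t_2)$ using $\Pi$, and $\cF(u)$ using $S_\nu$. There are four kinds of contribution to \eqref{goal}.

\emph{Smooth terms.} Each of $f=\Pi u(t_2)$, $S_\nu\cF(u)$ and $R_1$ satisfies $\|f\|_{j,3}\le C_j\nu^j(\En+A^2)$ for all $j$. This follows from Lemma \ref{sob}, from \eqref{quad} and \eqref{smooth}, and from the chain rule, respectively. By Lemma \ref{energy},
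\[
\|\dot S_\la U(t_0,\tau)f\|_{k,3}\les\la^{k-N_2}\nu^{N_2}\la^{C_0K'}(\En+A^2)\le\la^{-2}(\En+A^2).
\]
Integration in $\tau$ costs only a factor $T'$.

\emph{The quadratic remainder.} Taylor's formula gives
\[
\|R_2\|_{0,3}\les\|u-v\|_{1,3}\|u-v\|_{n+1,3}\les\nu^{n+2-2k}A^2 .
\]
Since $t_0-\tau\le T+1$ on the support of $\chi$, Lemma \ref{energy} bounds the contribution by
\[
C(T+1)\la^{k+C_0K}\nu^{n+2-2k}A^2\les\la^{C_0K+n+5-k}A^2\le\la^{-1}A^2 .
\]

\emph{The intermediate past.} We have $\|(1-S_\nu)\cF(u)\|_{n,3/2}\les\nu^{n+1-k}A^2$, and $t_0-\tau\ge T$ on the support of $1-\chi$. By \eqref{D1}, the contribution is at most
\[
C\la^ke^{-T/25}\nu^{n+1-k}A^2\les\la^{n+2-K/25}A^2=\la^{-1}A^2 .
\]

\emph{The remote past.} The operator $P$ is unperturbed between $t_2$ and $t_1$. Therefore $U(t_0,t_2)(1-\Pi)u(t_2)=U(t_0,t_1)w$, where
\[
w=(1-\Pi)U_0(t_1)u(0)+\int_0^{t_2}(1-\Pi)U_0(t_1-\tau)\cF(u(\tau))\,d\tau .
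\]
By the spectral theorem, the first term has norm $O(\nu^{-2k}\ep)$ in $H^1\times L^2$. If the integral is present, then $t_1-\tau\ge T'-T-1$ in it. Write $1-\Pi=\sum_\mu\beta(\sqrt L/\mu)$, summed over $\mu=2^j\nu$ with $j\ge1$. We may use \eqref{D0}, because $\Lambda^{N_*}\le\mu^{2N_*}$. Together with \eqref{quad} it gives
\[
\|w\|_{0,3}\les\nu^{-2k}\ep+\nu^{\sigma+1-k}\big(\la^{-c(K'-K)/3}+\nu^{-N}\big)A^2 .
\]
Applying $\dot S_\la U(t_0,t_1)$ costs a factor $\la^{k+C_0K}$. The contribution is thus at most a constant times
\[
\la^{C_0K+2-k}\ep+\la^{C_0K+\sigma+2}\big(\la^{-c(K'-K)/3}+\nu^{-N}\big)A^2\les\la^{-1}(\ep+A^2),
\]
if $N$ is large. This proves \eqref{goal} and Proposition \ref{apriori}.

\subsection{Completion of the bootstrap argument}
Take $s=2k$. By bounded geometry and finite speed of propagation, the usual local theory applies on $M$; see \cite{So}. There is a unique local solution in $C(H^{s+1}\times H^s)$. It continues, and retains any additional smoothness, as long as $A$ remains small. The quantity $A$ is continuous in $t_*$, and $A\les\ep$ at $t_*=0$.

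For a variational equation the energy
\[
\tfrac12\|u\|_E^2+\int_M\Big(\pa_t\phi\,\frac{\pa\mathcal N}{\pa(\pa_t\phi)}-\mathcal N\Big)dx
\]
is conserved. The integral is $O(\|u\|_{k,3}^3)$, so $\En\les\ep+A^{3/2}$. Proposition \ref{apriori} then gives
\begin{equation}\label{boot}
A\le C\Lambda^k(\ep+A^{3/2})\qquad\text{whenever }A\le\delta_0 .
\end{equation}

If $M$ is cocompact, we fix $\Lambda$. By continuity $A\les\ep$ for all $t_*$, so the solution is global in the future.

In general we take $\Lambda=\ep^{-1/(4k)}$ and $N_*=4kN$. For $t_*\le\ep^{-N}$, \eqref{boot} reads $A\le C\ep^{3/4}+C\ep^{-1/4}A^{3/2}$. If $A\le3C\ep^{3/4}$, the last term is $O(\ep^{7/8})$. By continuity $A\le2C\ep^{3/4}$ for small $\ep$, and the solution reaches the time $\ep^{-N}$.

Reversing time preserves our assumptions. Theorems \ref{main} and \ref{long} follow.

\section{Dispersive estimates for the unperturbed wave operator}\label{S4}

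For $\Re\la,\Im\la>0$, let $G_\la(x,y)$ be the kernel of $(L-\la^2)^{-1}$. Throughout this section $\mu$ is large, $\Re\la$ is comparable to $\mu$, and $|\Im\la|\le1/4$. If a function is only Lipschitz, $|\na\cdot|$ denotes its local Lipschitz constant. For functions, or vector fields at $x$, on $M\times M$ we set
\[
\|a\|_{(\alpha)}=\sup|a|+\sup e^{\alpha r}|\na_ya| .
\]

\subsection{An exponential parametrix}
Fix a large integer $N$, on which the implicit constants may depend. The Hadamard parametrix \cite[\S17.4]{Ho} has the form
\[
H=\sum_{l=0}^N\alpha_l(x,y)\mathsf F_l,\qquad \mathsf F_l=c_l(\la/r)^{\frac n2-l-1}H^{(1)}_{\frac n2-l-1}(\la r),
\]
and satisfies $(L_x-\la^2)H=\delta_y+(L_x\alpha_N)\mathsf F_N$. Here $\alpha_0=(r^{n-1}/J)^{1/2}$, and the $\alpha_l$ are smooth, with bounded derivatives on each set $\{r\le R\}$. For $r\le3$, the standard bounds for Hankel functions give
\[
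|H|+|\na_xH|\les\mu^nr^{1-n},\qquad |\mathsf F_N|+|\pa_r\mathsf F_N|\les\mu^{(n-1)/2-N}.
\]

Insert the large-argument expansions of the Hankel functions into the full series $\sum_l\alpha_l\mathsf F_l$, and take the logarithm as a formal power series in $\la^{-1}$. For $r>0$ this yields a formal solution
\[
\kappa\exp\Big(i\la r+\sum_{j\ge0}\la^{-j}\psi_j\Big),\qquad \psi_0=-\tfrac12\log J,
\]
where $\kappa$ is a nonzero constant times $\la^{(n-3)/2}$ and the $\psi_j$ are regular. Substitution into the equation gives
\[
2i\pa_r\psi_{j+1}=m\delta_{j0}-\Delta_x\psi_j-\sum_{a+b=j}\langle\na_x\psi_a,\na_x\psi_b\rangle,
\]
where the bracket is complex bilinear. By Lemma \ref{class} and induction, every $\psi_j$ lies in $\mathcal C$. Define
\[
\Psi=\vartheta(r)\Big(i\la r+\sum_{j=0}^N\la^{-j}\psi_j\Big),\quad \Phi=\kappa e^\Psi,\quad Q=(1-\vartheta(r-1))(H-\Phi),\quad G^0_\la=Q+\Phi .
\]
These functions are holomorphic in $\la$ and invariant under isometries. Both $\Re\Psi$ and $\mu^{-1}\Psi$ satisfy the bounds of $\mathcal C$ uniformly in $\la$. The function $Q$ is supported in $r\le3$, and $|Q|+|\na_xQ|\les\mu^nr^{1-n}$.

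Define $q$ and $\ee$ by
\begin{equation}\label{param}
(L_x-\la^2)\Phi=q\Phi,\qquad (L_x-\la^2)G^0_\la=\delta_y+\ee\Phi .
\end{equation}
Then
\begin{equation}\label{err}
\|\ee\|_{(1/2)}\les\mu^{2-N},\qquad \|q\|_{(1/2)}\les\mu^3,\qquad q=\ee\ \text{ for }r\ge3 .
\end{equation}
Indeed, for $r\ge2$ the function $\la^Nq$ is a polynomial in $\la^{-1}$ with coefficients in $\mathcal P$. For $2\le r\le3$, the function $(H-\Phi)/\Phi$ and its derivatives are $O(\mu^{-N-1})$. The remaining part of $\ee$ comes from $\mathsf F_N$.

For cocompact $M$ we shall correct the parametrix to an exact formula.

\begin{proposition}\label{green}
Let $M$ be cocompact and $N=2n+9$. There is $c_0\in(0,1/60]$, depending only on $M$, with the following property. For large $\mu$ there is a function $v(\la;x,y)$, holomorphic on $\D=\{|\la-\mu|<c_0\}$, such that $|v|\le\mu^{-1}(1+r)$ and
\[
G_\la=Q+\Phi e^v\qquad(\la\in\D,\ \Im\la>0).
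\]
\end{proposition}

The proof occupies the next three subsections, in which $M$ is cocompact.

\subsection{Cancellation of the reflected waves}
Let $\gf_t$ be the geodesic flow, $\pi$ the base point projection, and $d\bar\omega$ the Liouville probability measure on $SM_0$. Liverani's theorem \cite{Li} provides $c_1>0$ such that, for Lipschitz functions $A_1,A_2$ on $SM_0$ and $t\ge0$,
\begin{equation}\label{mix}
\Big|\int A_1\,(A_2\circ\gf_t)\,d\bar\omega-\int A_1\,d\bar\omega\int A_2\,d\bar\omega\Big|\les e^{-c_1t}\|A_1\|_{\rm Lip}\|A_2\|_{\rm Lip}.
\end{equation}
Put $T=K_1\log\mu$ and $c_0=1/(6K_1)$, so that $e^{3c_0T}=\mu^{1/2}$. The constant $K_1\ge10$ will be chosen below in terms of $M$ only. Let $\D^+=\D\cap\{\Im\la>c_0/2\}$.

A wave that travels from $p$ to $z$ and back carries the factor $\Theta(p,z)=e^{\Psi(p,z)+\Psi(z,p)}$. For $d=d(p,z)\ge2$,
\begin{equation}\label{theta}
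\Theta(p,z)=J(p,z)^{-1}e^{2i\la d+O(d/\mu)} .
\end{equation}
In polar coordinates the factor $J^{-1}$ cancels the volume density, so
\begin{equation}\label{shell}
\int_{l\le d(p,z)\le l+1}|\Theta(p,z)|\,dz\les
\begin{cases}e^{3c_0l},&\la\in\D,\\ e^{-c_0l/2},&\la\in\D^+.\end{cases}
\end{equation}

Let $\mathcal B$ be the Banach algebra of continuous functions $f(\la;x,y)$ that are holomorphic in $\la\in\D$, invariant under the diagonal action of $\Gamma$, and satisfy $\|f\|:=\sup_\la\|f\|_{(1/4)}<\infty$. We use the same norm for invariant vector fields. Let $\mathcal W$ be the space of functions on $M$ for which
\[
\|W\|_p=\sup|W|+\mu^{-1}\sup_ze^{d(p,z)/2}|\na W(z)|
\]
is finite. The space does not depend on the point $p$, and $\|W\|_{p'}\le e^{d(p,p')/2}\|W\|_p$. By Cauchy's formula, a bounded and pointwise holomorphic family in $\mathcal W$ is holomorphic in norm.

\begin{lemma}\label{key}
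Let $f\in\mathcal B$ and $p\in M$. The functional
\begin{equation}\label{mdef}
\mm_p(W)=\int W(z)\Theta(p,z)f(z,p)\,dz
\end{equation}
on $\mathcal W$ extends holomorphically from $\D^+$ to $\D$, and $|\mm_p(W)|\les\mu\|f\|\|W\|_p$.
\end{lemma}

\begin{proof}
We split each geodesic $[p,z]$ at a point $p'$ at distance about $T$ from $p$. This gives a renewal equation for $\mm$, which is a contraction because of mixing.

\emph{Step 1: a partition of unity.} Fix $0\le\chi\in C_c^\infty((-1,1))$ with $\sum_{l\in\mathbb Z}\chi(\cdot-l)=1$, and a large constant $R$. For $s\in\R$ and $d(p,p')\ge R$, put
\[
\zeta_s(p,p',z)=\frac{\chi(s)\,\chi((p|z)_{p'})\,\vartheta(d(p',z)/R)}{\int\chi\big(s+d(p,p'')-d(p,p')\big)\chi((p|z)_{p''})\,dp''},\qquad
Y_s=\zeta_s\,\frac{\Theta(p,z)}{\Theta(p,p')\Theta(p',z)} ,
\]
with $\zeta_s=0$ where the numerator vanishes. Elsewhere, \eqref{thin} shows that $p''$ ranges over a set within bounded distance of $p'$. The denominator is comparable to $1$, since its integrand is bounded below near the point of $[p,z]$ at distance $d(p,p')-s$ from $p$. For $s=d(p,p')-T$ the denominator is independent of $p'$. Hence
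\begin{equation}\label{unity}
\int\zeta_{d(p,p')-T}(p,p',z)\,dp'=1\qquad\text{if }d(p,z)\ge T+2R+1 .
\end{equation}

By Lemma \ref{defect} applied to $\vartheta(r)r$, the functions $\zeta_s$ and $\pa_s\zeta_s$ satisfy \eqref{tame} in the variables $(p,p',z)$. The quotient of the $\Theta$'s equals $e^u$ with $u=[\log\Theta]$. Here $\Re u$ is bounded and $\mu^{-1}u$ satisfies \eqref{tame}. Regarding $Y_s$ as a function of $z$, we obtain
\begin{equation}\label{Y}
\|Y_s\|_{p'}+\|\pa_sY_s\|_{p'}\les1,\qquad \|\na_{p'}Y_s\|_{p'}\les\mu,\qquad \|\na_pY_s\|_{p'}\les\mu e^{-d(p,p')/2}.
\end{equation}

\emph{Step 2: the renewal equation.} Consider the Banach space of families $\mm=(\mm_p)_{p\in M}$ of functionals on $\mathcal W$ that are holomorphic in $\la$, locally Lipschitz in $p$, and satisfy $\mm_{\gamma p}(W\circ\gamma^{-1})=\mm_p(W)$ for $\gamma\in\Gamma$. Its norm is
\[
\|\mm\|=\sup\big\{|\mm_p(W)|+\mu^{-2}|\na_p\mm_p(W)|:\ \la\in\D,\ p\in M,\ \|W\|_p\le1\big\}.
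\]
On this space define
\[
(\cK\mm)_p(W)=\int\Theta(p,p')\,\mm_{p'}\big(WY_{d(p,p')-T}(p,p',\cdot)\big)\,dp' .
\]
For $\la\in\D^+$, the family \eqref{mdef} has finite norm by \eqref{shell}. By Fubini's theorem it solves $\mm=\cK\mm+\mm^0$, where $\mm^0$ is given by \eqref{mdef} with $f$ replaced by
\[
f^0(z,p)=f(z,p)-\int\zeta_{d(p,p')-T}(p,p',z)f(z,p')\,dp' .
\]
In this integral $|f(z,p)-f(z,p')|\les e^{-(d(p,z)-T)/4}\|f\|$, by \eqref{holder}. Using \eqref{unity} and its derivative in $p$, we find
\[
|f^0|+|\na_pf^0|\les\min\big(1,e^{-(d(p,z)-T)/4}\big)\|f\| .
\]
Since $3c_0<1/4$, the integral $\mm^0$ converges absolutely on all of $\D$, and $\|\mm^0\|\les\mu^{1/2}\|f\|$.

We shall prove that $\|\cK\|\le1/2$, by an argument valid for each fixed $\la\in\D$. Then $(1-\cK)^{-1}\mm^0$ agrees with \eqref{mdef} on $\D^+$ and is the required extension.

\emph{Step 3: reduction to a correlation.} Let $\|\mm\|\le1$ and $\|W\|_p\le1$. On the support of $Y=Y_{d(p,p')-T}$ we have $d(p,z)\ge T+d(p',z)-3$ and $(z|p')_p\ge T-2$. By \eqref{holder}, on that support
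\[
|W(z)-W(p')|+e^{d(p',z)/2}|\na W(z)|\les\mu e^{-T/2}\le\mu^{-1}.
\]
Consequently $\|(W-W(p'))Y\|_{p'}\les\mu^{-1}$, and multiplication by $W$ preserves the bounds \eqref{Y}. As $|\na_p\Theta|\les\mu|\Theta|$, \eqref{shell} gives $|\na_p(\cK\mm)_p(W)|\les\mu^{3/2}$. This suffices for the gradient part of the norm.

For the other part, put $Z_s(p,p')=\mm_{p'}(Y_s(p,p',\cdot))$. This function is $\Gamma$-invariant, vanishes for $|s|\ge1$, and satisfies
\begin{equation}\label{Z}
|Z_s|+|\pa_sZ_s|\les1,\qquad |\na_{p'}Z_s|\les\mu^2,\qquad |\na_pZ_s|\les\mu e^{-d(p,p')/2}.
\end{equation}
By \eqref{theta}, $(\cK\mm)_p(W)=e^{2i\la T}I(p)+O(\mu^{-1/2}T)$, where, with $d=d(p,p')$,
\[
I(p)=\int e^{2i\la(d-T)}W(p')Z_{d-T}(p,p')\frac{dp'}{J(p,p')}
=\int e^{2i\la s}\int_{S_pM}W(\pi\gf_{T+s}\omega)Z_s(p,\pi\gf_{T+s}\omega)\,d\omega\,ds .
\]
Since $|e^{2i\la T}|\le\mu^{1/2}$, it remains to prove that $|I(p)|\les\mu^{-1}$.

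\emph{Step 4: mixing.} We thicken the sphere $S_pM$, following Margulis \cite{Ma}. For fixed $W$, the first formula for $I$ shows that $|\na I|\les\mu$. Let $\varphi$ be a probability density on $B(p,\mu^{-2})$ with Lipschitz norm $O(\mu^{2n+2})$. Then $I(p)=\int\varphi I+O(\mu^{-1})$. Put $T_0=4\log\mu$ and
\[
A_1(\omega)=\varphi(\pi\omega)W(\pi\gf_{T_0}\omega),\qquad A_{2,s}(\omega)=Z_s(\pi\gf_{-T_0}\omega,\pi\omega).
\]
Integrating the bounds for $\na W$ and $\na_pZ_s$ along the geodesic, and using $\mu e^{-T_0/2}=\mu^{-1}$, we get
\[
I(p)=\int e^{2i\la s}\int_{SM}A_1\,(A_{2,s}\circ\gf_{T+s})\,d\omega\,dx\,ds+O(\mu^{-1}).
\]
Both functions descend to $SM_0$, the first because it is supported over a small ball and the second by invariance. The Lipschitz constant of $\gf_t$ is $O(e^{C|t|})$. Their Lipschitz norms are therefore $O(\mu^{C_1})$, where $C_1$ depends only on $M$.

Fix $K_1\ge(2C_1+1)/c_1$. By \eqref{mix},
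\[
I(p)=\int_{SM}A_1\,d\omega\,dx\cdot\int e^{2i\la s}\Big(\int A_{2,s}\,d\bar\omega\Big)ds+O(\mu^{-1}).
\]
The first factor is bounded. The second is $O(\mu^{-1})$, by \eqref{Z} and an integration by parts in $s$.
\end{proof}

\subsection{Composition estimates}
Let $\kk(x,z,y)=\Phi(x,z)\Phi(z,y)/\Phi(x,y)$.

\begin{lemma}\label{comp}
Let $f\in\mathcal B$. Let $a$ be a continuous invariant function or vector field, holomorphic in $\la$, with $\|a\|_{(1/2)}\le1$. The integrals
\[
\mathcal If(x,y)=\int\kk\,f(z,y)\,dz,\qquad \mathcal T_af(x,y)=\int\big(a(x,z)-a(x,y)\big)\kk\,f(z,y)\,dz
\]
extend holomorphically from $\D^+$ to $\D$. The extensions are continuous and invariant, and
\[
|\mathcal If|+|\na_y\mathcal If|\les\mu^{n+1}(1+r)\|f\|,\qquad \|\mathcal T_af\|\les\mu^{n+1}\|f\| .
\]
\end{lemma}

\begin{proof}
Let $\|f\|\le1$ and fix $x,y$. We decompose the $z$ integral according to where $z$ branches off $[x,y]$. For $0\le l\le\lceil r\rceil$, let $\chi_l(z)=\chi((y|z)_x-l)$, and let $p=p_l\in[x,y]$ be at distance $\min(l,r)$ from $x$. By \eqref{thin}, the products $(x|z)_p$ and $(y|z)_p$ are bounded on the support of $\chi_l$, and $(x|y)_z=d(p,z)+O(1)$ there. Applying \eqref{holder} to $\na_z(\vartheta(d)d)$ shows that $\|\chi_l\|_p\les1$. On this support,
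\[
\kk=\kappa\,\Theta(p,z)\exp\big([\Psi](x,p,z)+[\Psi](z,p,y)-[\Psi](x,p,y)\big).
\]
By Lemma \ref{defect}, the exponential is bounded and its $z$-gradient is $O(\mu e^{-d(p,z)/2})$. Thus \eqref{shell} gives, on $\D$,
\begin{equation}\label{abs}
\int\chi_l|\kk|e^{-d(p_l,z)/4}dz\les|\kappa| .
\end{equation}
Moreover $f(z,y)=f(z,p)+O(e^{-d(p,z)/4})$ by \eqref{holder}. We apply Lemma \ref{key} to the main term and \eqref{abs} to the error. For any holomorphic family of weights $w(z)$, we obtain an extension to $\D$ with
\begin{equation}\label{tri}
\Big|\int w\,\kk\,f(z,y)\,dz\Big|\les|\kappa|\mu\sum_l\|\chi_lw\|_{p_l}.
\end{equation}

For $w=1$ the sum is $O(1+r)$. For $w=a(x,z)-a(x,y)$, \eqref{holder} and $d(x,z)=l+d(p_l,z)+O(1)$ give $\|\chi_lw\|_{p_l}\les e^{-l/2}$. This proves the pointwise bounds.

Now let $\delta=d(y,y')\le1$. We have $\kk(x,z,y')=e^{\xi}\kk(x,z,y)$, where
\[
\xi(z)=\Psi(z,y')-\Psi(z,y)-\Psi(x,y')+\Psi(x,y).
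\]
The real part of $\xi$ is bounded. On the support of $\chi_l$, \eqref{holder} and the bounds of $\mathcal C$ give
$|\xi|+e^{d(p_l,z)/2}|\na\xi|\les\mu\delta e^{-(r-l)/2}$. With $w=a(x,z)-a(x,y)$,
\begin{align*}
\mathcal T_af(x,y')-\mathcal T_af(x,y)={}&\big(a(x,y)-a(x,y')\big)\mathcal If(x,y')+\int w(e^\xi-1)\kk\,f(z,y)\,dz\\
&+\int we^\xi\kk\,\big(f(z,y')-f(z,y)\big)dz .
\end{align*}
By \eqref{tri}, the first two terms are $O(|\kappa|\mu^2\delta(1+r)e^{-r/2})$. By \eqref{abs}, the last converges absolutely on $\D$ and is bounded by
\[
C|\kappa|\delta\sum_le^{-l/2}e^{-(r-l)/4}\les|\kappa|\delta e^{-r/4}.
\]
This proves the bound for $\mathcal T_af$. The same computation with $w=1$, without the first term, bounds $\na_y\mathcal If$. Continuity and invariance hold on $\D^+$, and pass to $\D$ by Vitali's theorem and unique continuation.
\end{proof}

\subsection{The Riccati equation}
We now prove Proposition \ref{green}. For $f\in\mathcal B$, put
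\[
v=\mathcal If+v_1,\qquad v_1(x,y)=\int Q(x,z)e^{\Psi(z,y)-\Psi(x,y)}f(z,y)\,dz .
\]
For $d(x,z)\le3$ the exponential is bounded and its $y$-gradient is $O(\mu e^{-r/2})$. Hence $\|v_1\|\les\mu^{n+1}\|f\|$ and $\|\na_xv_1\|\les\mu^{n+2}\|f\|$. Define
\[
\mathcal Vf=\mathcal T_{\na_x\Psi}f+\na_xv_1,\qquad \mathcal Rf=\mathcal T_\ee f-\ee v_1 .
\]
Lemma \ref{comp} and \eqref{err} give $\|\mathcal Vf\|\les\mu^{n+2}\|f\|$ and $\|\mathcal Rf\|\les\mu^{n+3-N}\|f\|$.

On $\D^+$ all integrals converge absolutely. There $\na_xv=\mathcal Vf$ and $\Phi v=\int G^0_\la(x,z)(\Phi f)(z,y)\,dz$, so by \eqref{param}
\[
(L_x-\la^2)(\Phi v)=\Phi\,(f+\ee v+\mathcal Rf).
\]
In particular $v(\cdot,y)\in W^{2,p}_{\rm loc}$ for all $p<\infty$, and
\[
-\Delta_xv-2\langle\na_x\Psi,\na_xv\rangle=f+\mathcal Rf+(\ee-q)v .
\]
Since $(L_x-\la^2)Q=\delta_y+(\ee-q)\Phi$, the chain rule gives
\begin{equation}\label{ricc}
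(L_x-\la^2)(Q+\Phi e^v)=\delta_y+\Phi e^v\big(f-\mathcal S(f)\big),
\end{equation}
where
\[
\mathcal S(f)=-\ee-\mathcal Rf+\langle\mathcal Vf,\mathcal Vf\rangle+(q-\ee)(e^{-v}-1+v).
\]

The last term is supported in $r\le3$, where $|v|+|\na_yv|\les\mu^{n+1}\|f\|$. Thus $\mathcal S$ maps the ball $\|f\|\le\mu^{3-N}$ into $\mathcal B$, with Lipschitz constant $O(\mu^{2n+8-N})=O(\mu^{-1})$. Also $\|\mathcal S(0)\|\les\mu^{2-N}$. Hence $\mathcal S$ has a fixed point in this ball, and for it $|v|\le\mu^{-1}(1+r)$.

For $\la\in\D^+$ and $r\ge3$ we have $|\Phi e^v|^2\les|\kappa|^2J^{-1}e^{-c_0r/2}$. So the operator with kernel $Q+\Phi e^v$ maps $C_c^\infty$ into $L^2$. By \eqref{ricc} it is a right inverse of $L-\la^2$. As $L$ is essentially self-adjoint, it is the resolvent. The identity extends to $\D\cap\{\Im\la>0\}$ by analyticity, which proves Proposition \ref{green}.

\subsection{Proof of Theorem \ref{free}}
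Take $t\ge0$, the other case being symmetric, and let $\psi(\xi)=\beta(\xi/\mu)e^{it\xi}$. For $\la=\xi+i\eta$, the function $\frac2\pi\Im\frac{\la}{\tau^2-\la^2}$ is the sum of the Poisson kernels at height $\eta$ evaluated at $\tau-\xi$ and $\tau+\xi$. The $C^{1/2}$ norm of $\psi$ is $O(\jt^{1/2})$, and $\psi$ vanishes on $(-\infty,0]$. By the spectral theorem,
\begin{equation}\label{stone}
\psi(\sqrt L)=\frac2\pi\int\psi(\xi)\Im\big[(\xi+i\eta)G_{\xi+i\eta}\big]d\xi+O_{L^2\to L^2}\big((\eta\jt)^{1/2}\big).
\end{equation}

Suppose that a kernel $\tilde G_\la$ is holomorphic for $\Re\la$ comparable to $\mu$ and $|\Im\la|<4c$, and that $|\tilde G_\la|\les\mu^n(1+r^{1-n})$ there. We claim that, for $0<\eta\le c$ and every $N'$,
\begin{equation}\label{shift}
\Big\|\int\psi(\xi)\Im\big[(\xi+i\eta)\tilde G_{\xi+i\eta}\big]d\xi\Big\|_{X^{0,1}\to X^{0,\infty}}\les\mu^{n+2}\big(e^{-ct}+(\mu\jt)^{-N'}\big).
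\end{equation}
By reflection, the imaginary part extends holomorphically in $\xi$ to $|\Im\xi|\le c$. Extend $\beta(\xi/\mu)$ to $\xi+i\tau$ by $\sum_{j\le N'}\beta^{(j)}(\xi/\mu)(i\tau/\mu)^j/j!$, whose $\bar\pa$ derivative is $O(\mu^{-N'-1}|\tau|^{N'})$. Stokes' theorem on $0\le\tau\le c$ bounds the kernel by $1+r^{1-n}$ times the right side of \eqref{shift}. Schur's test on pairs of balls proves the claim.

If $M$ is cocompact, the extensions given by Proposition \ref{green} agree on overlapping discs. Since $J^{1/2}\gtrsim e^{r/2}$ for $r\ge1$, the resulting kernel $\tilde G=Q+\Phi e^v$ satisfies the assumptions of the claim with $c=c_0/4$. Letting $\eta\to0$ in \eqref{stone} proves the theorem in this case.

For general $M$ we take $\tilde G=G^0$, $c=1/16$, $N$ arbitrarily large, and $\eta=\mu^{-N/2}$. Let $\Im\la=\eta$, and put $\mathsf f(R)=\Im\int_{r=R}\bar\Phi\,\pa_r\Phi$. For $R\ge3$ this flux is positive, because $\Im\pa_r\Psi=\Re\la+O(1)$. Green's formula gives
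\[
\int_{3\le r\le R}(\Im\la^2+\Im\ee)|\Phi|^2dx=\mathsf f(3)-\mathsf f(R)\les\mu|\kappa|^2 .
\]
Since $|\ee|\ll\mu\eta$, it follows that $\|\Phi(\cdot,y)\|_{L^2}\les|\kappa|\eta^{-1/2}$. By \eqref{param}, $G^0_\la-G_\la=(L-\la^2)^{-1}(\ee\Phi)$, and hence
\[
\sup_y\|(G^0_\la-G_\la)(\cdot,y)\|_{L^2}\les(\mu\eta)^{-1}\mu^{2-N}|\kappa|\eta^{-1/2}\les\mu^{n-N/4}.
\]
We have $X^{0,1}\subset L^1\cap L^2$ and $L^2\subset X^{0,\infty}$. So the total error in \eqref{stone}, after replacing $G$ by $G^0$, is $O(\mu^{n+2-N/4}\jt^{1/2})$. As $N$ is arbitrary, \eqref{shift} completes the proof.

\section{Dispersive estimates for the perturbed wave operator}\label{S5}

We prove Theorem \ref{pert}. We may assume that $\tau=0$ is the left endpoint of $I$ and that $N$ is even. Only finitely many derivatives, their number depending on $N$, are used below. We take $k_0$ large enough to accommodate them.

\subsection{Phase functions}
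Fix $y\in M$, normal coordinates $x$ at $y$, and a unit vector $\omega\in T_yM$. We first extend $\omega\cdot x$ to an almost convex function on $M$. Let $\mathsf b$ be the Busemann function with $\mathsf b(y)=0$ and $\na\mathsf b(y)=\omega$. It is convex, and by Lemma \ref{class} its derivatives of positive order are bounded.

For small $\eta>0$, choose a cutoff $0\le\zeta\le1$ supported in $|x|\le\eta$ and equal to $1$ near $0$, with $|x||\na\zeta|+|x|^2|\na^2\zeta|\le\eta$. A slowly varying function of $\log|x|$ will do. Since $\omega\cdot x-\mathsf b$ vanishes to second order at $y$, the function $\varphi_0=\mathsf b+\zeta(\omega\cdot x-\mathsf b)$ satisfies
\[
\na\varphi_0=\na\mathsf b+O(\eta),\qquad \na^2\varphi_0=(1-\zeta)\na^2\mathsf b+O(\eta).
\]
Fix $\eta$ so that $\frac12\le|\na\varphi_0|\le2$ and $\na^2\varphi_0\ge-\frac14$. Then $\varphi_0=\omega\cdot x$ on a ball $B(y,r_0)$. The radius $r_0$ and the bounds on the derivatives of $\varphi_0$ are independent of $y$ and $\omega$.

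Write the principal part of $P$ as $\mathbf g^{\alpha\beta}\na_\alpha\na_\beta$. The quadratic form $\mathbf g$ at a covector $(\theta_0,\xi)$ factors as
\[
(\theta_0+p(t,x,\xi))(\theta_0-p(t,x,-\xi)),
\]
where $p=|\xi|(1+O(\ep'))$ is positively homogeneous in $\xi$. We solve
\begin{equation}\label{eik}
\pa_t\varphi+p(t,x,\na\varphi)=0,\qquad \varphi|_{t=0}=\varphi_0 .
\end{equation}
In this section we write
\[
\varrho=|\na\varphi|,\quad \nn=\na\varphi/\varrho,\quad B=\na\nn,\quad Y=\pa_\xi p(t,x,\nn),\quad D=\pa_t+\na_Y .
\]

\begin{lemma}\label{phase}
Given $j_0$ and $\delta>0$, if $k_0$ is large and $\ep'$ is small, then \eqref{eik} has a solution on $I\times M$. The tensor $B$ is bounded, and
\begin{equation}\label{B}
\langle BX,X\rangle\ge-C(e^{-t/2}+\ep')|X|^2,\qquad \tr B\ge\tfrac12\ \text{ for }t\ge2 .
\end{equation}
Moreover $\varrho^{\pm1}$, and the spacetime derivatives of $\nn$ and $\log\varrho$ of order at most $j_0$, are $O(e^{\delta t})$.
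\end{lemma}

\begin{proof}
Differentiating \eqref{eik} gives
\begin{equation}\label{burg}
D\nn=Z_1(t,x,\nn),\qquad D\log\varrho=Z_2(t,x,\nn),\qquad Y=\nn+Z_3(t,x,\nn),
\end{equation}
where the $Z_i$ are $O(\ep')$ in $C^{k_0-1}$. One more derivative gives
\[
DB+B^2+\operatorname{Rm}(\cdot,\nn)\nn=O\big(\ep'(1+|B|)^2\big).
\]
The range of $B$ lies in $\nn^\perp$. The restriction $B_\perp$ to $\nn^\perp$ is the second fundamental form of a level set of $\varphi$. It is symmetric, and $B_\perp\ge-\frac12$ initially.

Make the bootstrap assumption $|B|\le C_*$. Along a characteristic, choose an orthonormal frame of $\nn^\perp$ whose $D$-derivative is $O(\ep')$. In this frame
\[
B_\perp'=\mathsf R-B_\perp^2+O(\ep'),\qquad (B\nn)'=-B_\perp B\nn+O(\ep'),\qquad 1\le\mathsf R\le C .
\]
The least eigenvalue of $B_\perp$ increases at rate at least $\frac12$ while it lies in $[-\frac12,\frac12]$. It is therefore always at least $-\frac12$, and at least $\frac12$ for $t\ge2$. The largest eigenvalue is bounded by the maximum of its initial value and $\sqrt C+1$. The second equation then gives $|B\nn|\les e^{-t/2}+\ep'$. For large $C_*$ and small $\ep'$ this improves the bootstrap assumption and proves \eqref{B}.

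Over a time step depending only on $\sup|B|$, the projected characteristic flow is a local diffeomorphism of $M$ with bounded displacement. It is thus proper, and hence a diffeomorphism. The method of characteristics therefore continues the solution to all of $I$.

For $j\ge2$, differentiating \eqref{burg} gives $D\na^j\nn+\mathcal M_j\na^j\nn=Z$, where $Z$ is bounded by a polynomial in the lower derivatives. The operator $\mathcal M_j$ is $O(\ep')$ plus a sum of copies of $B$ or its transpose, each acting on one slot. By \eqref{B}, Gronwall's inequality and induction, $|\na^j\nn|\les\jt^{C_j}e^{C_j\ep't}$. The same argument applies to the derivatives of $\log\varrho$, while $|\log\varrho|\le C+C\ep't$. Time derivatives are recovered from \eqref{burg}.
\end{proof}

\subsection{Amplitudes}
For $\la\ge1$ we have $P(e^{i\la\varphi}\alpha)=e^{i\la\varphi}(i\la\mathcal L\alpha+P\alpha)$, where
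\[
\mathcal L\alpha=2\mathbf g(d\varphi,d\alpha)+\big(\mathbf g^{\beta\gamma}\na_\beta\na_\gamma\varphi-b^\beta\pa_\beta\varphi\big)\alpha .
\]
The factorization of $\mathbf g$ gives $\mathbf g(d\varphi,\cdot)=-\varrho(1+O(\ep'))D$. Write $d\varphi=\varrho\theta$ with $\theta=(-p(t,x,\nn),\nn)$. Then \eqref{burg} gives
\[
\mathbf g^{\beta\gamma}\na_\beta\na_\gamma\varphi=\mathbf g(\theta,d\varrho)+\varrho\,\mathbf g^{\beta\gamma}\na_\beta\theta_\gamma=-\varrho\big(\tr B+O(\ep')\big).
\]
Hence $\mathcal L=-2\varrho(1+O(\ep'))(D+\mathsf d)$ with $\mathsf d=\frac12\tr B+O(\ep')$. The $O(\ep')$ terms are functions of $(t,x,\nn,B)$, so their derivatives are controlled by Lemma \ref{phase}. By \eqref{B}, $\mathsf d\ge\frac15$ for $t\ge2$.

Solve the transport equations
\begin{equation}\label{transp}
i\mathcal L\alpha_j=-P\alpha_{j-1}\quad(0\le j\le N),\qquad \alpha_{-1}=0,
\end{equation}
with initial values that are supported in $B(y,r_0)$ and have bounded derivatives. Commuting with $\na^l$ produces copies of $B$ acting on the slots, a top-order term with coefficient $O(\ep')$, and lower derivatives with coefficients $O(e^{C\delta t})$. By \eqref{B} and induction on $j$ and $l$, each $\alpha_j$ and each of its derivatives that we use is $O(e^{-t/5+C_N\delta t})$. Time derivatives are again recovered from the equation. The amplitudes are supported in $B(y,r_0+2t)$.

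\subsection{Completion of the proof}
By a partition of unity and the triangle inequality in $\ell^1$, we may assume that $f=(f_0,f_1)$ is supported in $B(y,r_0/2)$. Let $\zeta_0\in C_c^\infty(B(y,r_0))$ equal $1$ on that ball. Then
\[
f=(2\pi)^{-n}\int\big(\hat f_0(\xi),\hat f_1(\xi)\big)\zeta_0e^{ix\cdot\xi}\,d\xi,\qquad
\int\big(\langle\xi\rangle|\hat f_0|+|\hat f_1|\big)d\xi\les\|f\|_{n,1}.
\]
The part $|\xi|\le1$ is placed in $w_2$, by Lemma \ref{energy} with $\nu=1$.

For $\xi=\la\omega$ with $\la\ge1$, consider the data $(d_0,\la d_1)\zeta_0e^{ix\cdot\xi}$, where $|d_0|,|d_1|\le1$. Let $\varphi_+$ be the phase constructed from $\omega$, and let $\varphi_-$ be minus the phase constructed from $-\omega$. Both are characteristic for $P$, and both equal $\omega\cdot x$ on $B(y,r_0)$ at $t=0$. Put
\[
\tilde w=\sum_\pm e^{i\la\varphi_\pm}\sum_{j=0}^N\la^{-j}\alpha_j^\pm ,
\]
where the amplitudes solve \eqref{transp} for the corresponding phase, with initial conditions
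\[
\sum_\pm\alpha_j^\pm=\delta_{j0}d_0\zeta_0,\qquad
\sum_\pm\big(i\pa_t\varphi_\pm\,\alpha_j^\pm+\pa_t\alpha_{j-1}^\pm\big)=\delta_{j0}d_1\zeta_0 .
\]
These conditions can be solved because $|\pa_t\varphi_+-\pa_t\varphi_-|\gtrsim1$ at $t=0$.

If $\delta$ is small in terms of $N$, then
\[
|\tilde w|+|\pa\tilde w|\les\la e^{-t/6}.
\]
Moreover, $P\tilde w=\la^{-N}\sum_\pm e^{i\la\varphi_\pm}P\alpha_N^\pm$ has bounded spatial derivatives up to order $N$, and is supported in $B(y,r_0+2t)$. Its $H^N$ norm is thus $O(e^{Ct})$, with the exponent $C$ depending only on $M$. The error in the Cauchy data is $O(1)$ in $H^{N+1}\times H^N$.

By Lemma \ref{energy}, the true solution differs from $(\tilde w,\pa_t\tilde w)$ by $O(e^{C_0t})$ in the norm $\|\cdot\|_{N,2}$, after enlarging $C_0$ in terms of $M$ only. Integrating in $\xi$, we put the approximate solutions in $w_1$ and the differences in $w_2$. This proves Theorem \ref{pert}.

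\section{Global existence for compressible fluids}\label{S6}

We prove Theorem \ref{fluid}. Since $M$ is diffeomorphic to $\R^n$ and $n\ge2$, we can write $\mathbf v_0=\na\phi_0$ with $\phi_0\in C_c^\infty(M)$. As $\la_0>0$, we have $\|\phi_0\|_{H^{s+1}}\les\|\mathbf v_0\|_{H^s}$.

Let $\mathsf h(\varrho)=\int_1^\varrho\mathsf p'(\tau)\tau^{-1}d\tau$ be the enthalpy, and define $\mathsf P$ near $0$ by $\mathsf P(\mathsf h(\varrho))=\mathsf p(\varrho)-\mathsf p(1)$. Then $\mathsf P'(\mathsf h(\varrho))=\varrho$ and $\mathsf P'(0)=\mathsf P''(0)=1$. Hence the Lagrangian
\[
\mathsf P\big(-\pa_t\phi-\tfrac12|\na\phi|^2\big)+\pa_t\phi
\]
has the form \eqref{lag} with $m=0$. Theorem \ref{main} gives a global smooth solution with data $\phi_0$ and $\phi_1=-\mathsf h(\varrho_0)-\frac12|\mathbf v_0|^2$.

Set $\mathbf v=\na\phi$ and $\varrho=\mathsf P'(-\pa_t\phi-\frac12|\na\phi|^2)$. The Euler--Lagrange equation is the first equation of \eqref{euler}. The gradient of the identity $\pa_t\phi+\frac12|\na\phi|^2+\mathsf h(\varrho)=0$ is the second.

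\section{Appendix: a Sobolev inequality for the shifted operators}

We prove Lemma \ref{sob}. It suffices to show that
\begin{equation}\label{S}
\|\phi\|_{X^{0,3}}\les\|\sqrt L\phi\|_{L^2}\qquad(\phi\in C_c^\infty(M)).
\end{equation}
Indeed, \eqref{S} extends to $H^1$ by density. On the spectral subspace $L\le1$, apply it to $L^l\phi$ and use local elliptic regularity. On the subspace $L>1$, use the spectral theorem and $H^j\subset X^{j,3}$. If $m>-\la_0$, then \eqref{S} is immediate. Two cases remain.

\emph{The case $m=-\rho^2$.} A domain of volume $V$ has perimeter at least $2\rho V$, because $\Delta r\ge2\rho$. Its perimeter is also at least $c_nV^{1-1/n}$, by \cite{Cr}. Let $u(V)$ be the decreasing rearrangement of $|\phi|$, let $w=V^{1/2}u$, and normalize $\|\sqrt L\phi\|_{L^2}=1$. By the coarea formula, for some fixed $V_0>0$,
\[
1\ge\int_0^\infty\big(4\rho^2V^2|u'|^2-\rho^2u^2\big)dV+\int_0^{V_0}V^2|u'|^2dV
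=4\rho^2\int_0^\infty V|w'|^2dV+\int_0^{V_0}V^2|u'|^2dV .
\]
Since $u/2=V^{1/2}w'-Vu'$, we get $w(V_0)^2\le\int_0^{V_0}u^2\,dV\les1$. The Cauchy--Schwarz inequality then gives $u(V)^2\les V^{-1}(1+\log(V/V_0))$ for $V\ge V_0$. Hence $\phi$ is bounded in $L^2+L^3\subset X^{0,3}$.

\emph{The case $m=-\la_0$ with $M$ cocompact.} By Ledrappier--Lim \cite[Theorem 1.3 and Section 2]{LL}, the minimal positive Green function $G_*$ of $L$ is locally integrable, and for some $\tau>0$
\[
G_*(x,y)\les e^{-\tau d(x,y)}\quad(d(x,y)\ge1),\qquad \int_{d(x,\cdot)=R}G_*(x,\cdot)^2\les1\quad(R\ge2).
\]
The second bound is attributed there to Hamenst\"adt. We also use the rapid decay property of hyperbolic groups, due to Jolissaint and de la Harpe \cite{dH}: convolution with a function $a$ supported on words of length at most $l$ has norm at most $C(1+l)^C\|a\|_{\ell^2}$ on $\ell^2(\Gamma)$.

Let $\Omega$ be a bounded fundamental domain and $o\in\Omega$, so that $X^{0,p}=\ell^p(\Gamma;L^2(\Omega))$. Let $a(\gamma)<\infty$ be the norm of $G_*:L^2(\gamma\Omega)\to L^2(\Omega)$, and let $a_l$ be the restriction of $a$ to $l\le d(o,\gamma o)<l+1$. For large $l$, bounding operator norms by Hilbert--Schmidt norms gives $\|a_l\|_{\ell^2}\les1$ and $\|a_l\|_{\ell^\infty}\les e^{-\tau l}$.

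By interpolation, convolution with $a_l$ maps $\ell^{3/2}$ to $\ell^3$ with norm $O((1+l)^Ce^{-\tau l/3})$, which is summable. For $\delta>0$ the kernel of $(L+\delta)^{-1}$ lies between $0$ and $G_*$. So $(L+\delta)^{-1}:X^{0,3/2}\to X^{0,3}$ is bounded uniformly in $\delta$. By the $TT^*$ argument, $\|\phi\|_{X^{0,3}}\les\|(L+\delta)^{1/2}\phi\|_{L^2}$. Letting $\delta\to0$ proves \eqref{S}.

\end{document}
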